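\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Symmetry of vector-valued group algebras]{Symmetry of vector-valued group algebras. A converse to the Bochner--Phillips theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the countable groups $G$ for which $\ell^1(G,A)$ is symmetric whenever the Banach $*$-algebra $A$ is symmetric: these are exactly the virtually abelian groups. The same answer is obtained for the preservation of radicality and of inverse-closedness. The method also gives a characterization of type I $C^*$-algebras and shows that spectral invariance can be lost on tensoring with a smooth irrational rotation algebra.
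\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wiener's lemma on absolutely convergent Fourier series has been extended in two directions: to noncommutative groups and to noncommutative coefficients. The basic result of the second kind is due to Bochner and Phillips. In the language of projective tensor products it reads as follows.

\begin{theorem}\label{BP}\cite{BP,Allan}
Let $A$ and $C$ be unital Banach algebras, with $C$ commutative. An element $u\in A\pt C$ is invertible if and only if $(\id\otimes\chi)(u)$ is invertible in $A$ for every character $\chi$ of $C$.
\end{theorem}

Thus for an abelian group $G$ the convolution algebra $\ell^1(G,A)=A\pt\ell^1(G)$ inherits the spectral properties of $A$. We are interested in three of them. A Banach $*$-algebra is \textit{symmetric} if its self-adjoint elements have real spectra. A Banach algebra is \textit{radical} if all its elements are quasinilpotent. A unital subalgebra $A$ of an algebra $D$ is \textit{inverse-closed} if it contains the inverse of each of its elements invertible in $D$. Each property passes from the coefficients to the convolution algebra when $G$ is abelian, and also when $G$ is \textit{virtually abelian}, that is, has an abelian subgroup of finite index. The problem is to find all groups for which this happens.

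For symmetry this is the group case of the tensor product problem, whose study goes back to Bonic \cite{Bonic}. The natural candidates are the nilpotent groups. Hulanicki \cite{Hul} proved that their $\ell^1$-algebras are symmetric. Leptin and Poguntke \cite{LP,Pog} proved that \textit{$\ell^1(G,A)$ is symmetric if $G$ is nilpotent and $A$ is a $C^*$-algebra}. A related Wiener lemma for twisted convolution is due to Gr\"ochenig and Leinert \cite{GL}. The known results on the other two properties also impose conditions on the coefficients. Shulman and Turovskii \cite{ST} showed that $R\pt B$ is radical for all $B$ if every compact subset of $R$ has joint spectral radius zero. Schweitzer \cite{Sch} obtained inverse-closedness of smooth crossed products by groups of polynomial growth under an assumption which he called strong spectral invariance. As far as we know, it has remained undecided whether such conditions are needed, even for the discrete Heisenberg group.

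We solve the problem for all countable groups (Theorem \ref{groups}): \textit{$\ell^1(G,A)$ is symmetric for every symmetric Banach $*$-algebra $A$ if and only if $G$ is virtually abelian.} The answer for radicality and for inverse-closedness is the same. When $G$ is not virtually abelian, symmetry already fails for some dense inverse-closed $*$-subalgebra $A$ of the unitized algebra of compact operators.

This is derived from a theorem on tensor products with an arbitrary algebra which is not of type I (Theorem \ref{main}). Another consequence is that \textit{a $C^*$-algebra $B$ is of type I if and only if $R\pt B$ is radical for every radical Banach algebra $R$}. We also show that \textit{inverse-closedness need not survive the passage to the smooth crossed product by an irrational rotation.} In particular, neither symmetry nor radicality is stable under projective tensor products. The point of our results is that the second factor is prescribed and may have polynomial growth. For nondiscrete locally compact groups we obtain only a necessary condition.

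Our tool is a sequence of iterated Capelli polynomials. Capelli polynomials of large order vanish on matrices of a fixed size (see \cite{Rowen}). We prove an asymptotic form of this fact: on the exponential scale, rank one perturbations do not raise the natural bound for the iterated polynomials (Proposition \ref{key}). On the other hand, a representation without compact operators allows one to choose the polynomials so that their values decay at most exponentially. The general plan, to divide a free algebra by a graded ideal which forces nilpotence but spares prescribed elements, is familiar from the work of Golod \cite{Golod} and Smoktunowicz \cite{Smok} on nil rings.

\section{Preliminary results}

\subsection{Notation}

The scalars are complex, and involutions of Banach algebras are isometric. We write $A^1$ for the unitization of $A$, $M_n(A)$ for the matrix algebra over $A$, and $\rho(a)$ for the spectral radius. A \textit{Fr\'echet algebra} is a complete algebra whose topology is given by submultiplicative seminorms $q_1\le q_2\le\cdots$. Banach algebras are included. The symbol $\pt$ denotes the completed projective tensor product. For a Hilbert space $H$, the algebras of bounded and of compact operators are $\cB(H)$ and $\cK(H)$.

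A sequence of numbers $c_n\ge0$ is \textit{subexponential} if $\limsup c_n^{1/n}\le1$.

\subsection{Virtually abelian groups}

We use three known facts on matrices. If $A$ is symmetric, then so is $M_n(A)$ \cite{Lep,Palmer}. If $R$ is radical, then so is $M_n(R)$. If a unital Banach algebra $A$ is continuously embedded in a Banach algebra $D$ as a dense inverse-closed subalgebra, then $M_n(A)$ is inverse-closed in $M_n(D)$ \cite{Swan,SchM}. Recall also that symmetry passes to unitizations and to closed $*$-subalgebras \cite{Palmer}. The next statement is the classical half of Theorem \ref{groups}.

\begin{proposition}\label{va}
Let $G$ be a virtually abelian group.
\begin{itemize}
\item[(i)] If $A$ is a symmetric Banach $*$-algebra, then $\ell^1(G,A)$ is symmetric.
\item[(ii)] If $R$ is a radical Banach algebra, then $\ell^1(G,R)$ is radical.
\item[(iii)] If $A\subset D$ is a continuous, dense and inverse-closed inclusion of unital Banach algebras, then $\ell^1(G,A)$ is inverse-closed in $\ell^1(G,D)$.
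\end{itemize}
\end{proposition}

\begin{proof}
Let $t_1\Gamma,\dots,t_n\Gamma$ be the cosets of an abelian subgroup $\Gamma$. For a unital Banach algebra $A$ the formula $\iota(f)_{ij}(\gamma)=f(t_i\gamma t_j^{-1})$ defines a unital topological embedding of algebras
\[
\iota:\ell^1(G,A)\longrightarrow M_n(A)\pt\ell^1(\Gamma).
\]
It preserves the involution if $A$ has one. By Theorem \ref{BP}, the spectrum of an element of the right-hand algebra is the union of the spectra of its values in $M_n(A)$. Adjoining units to the coefficients, we get (i) and (ii).

In (iii) the same argument shows that each $f\in\ell^1(G,A)$ has the same spectral radius in $\ell^1(G,A)$ and in $\ell^1(G,D)$. If $f$ is invertible in $\ell^1(G,D)$, density gives $g\in\ell^1(G,A)$ with $\rho(1-fg)<1$ and $\rho(1-gf)<1$. Then $fg$ and $gf$, and hence $f$, are invertible in $\ell^1(G,A)$.
\end{proof}

\subsection{Algebras of type I}

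A $C^*$-algebra is \textit{of type I} if the image of each irreducible representation contains a nonzero compact operator. By the theorems of Glimm and Sakai, this holds if and only if each nonzero quotient $B$ contains a positive element $e\ne0$ such that $eBe$ is commutative \cite[Section IV.1]{Black}.

\begin{proposition}\label{typeI}
If $R$ is a radical Banach algebra and $B$ is a $C^*$-algebra of type I, then $R\pt B$ is radical.
\end{proposition}

\begin{proof}
Otherwise $R\pt B$ has a continuous strictly irreducible representation on a Banach space $X$. Since $R\pt B$ is an ideal of $R^1\pt B^1$, the representation comes from commuting bounded actions of $R$ and $B$ on $X$. Passing to a quotient of $B$, we may suppose that $B$ acts faithfully.

Take a positive $e\neq0$ in $B$ such that $C=\overline{eBe}$ is commutative, and take $\xi\in X$ with $e^2\xi\ne0$. There is $u\in R\pt B$ with $ue^2\xi=\xi$. Then $v=(1\otimes e)u(1\otimes e)$ fixes the nonzero vector $e\xi$. But $v$ is the image of an element of $R\pt C$, so it is quasinilpotent by Theorem \ref{BP}. This is a contradiction.
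\end{proof}

By an \textit{antiliminal representation} of a unital Fr\'echet algebra $B$ we mean a continuous unital homomorphism $\pi:B\to\cB(H)$, $H\ne0$, such that $\pi(B)$ is self-adjoint and irreducible and its norm closure contains no nonzero compact operator. If the enveloping $C^*$-algebra of a Banach $*$-algebra $B$ is not of type I, then $B^1$ has such a representation.

\section{Capelli towers}

\subsection{Capelli polynomials in operators}

Put
\[
\Cp(a_0,\dots,a_N;m_1,\dots,m_N)=\sum_{\sigma}\operatorname{sgn}(\sigma)\,
a_0m_{\sigma(1)}a_1\cdots m_{\sigma(N)}a_N,
\]
where $\sigma$ runs over the permutations of $\{1,\dots,N\}$. This expression is linear in each argument and vanishes if $m_1,\dots,m_N$ are linearly dependent. For operators on a Hilbert space,
\begin{equation}\label{adj}
\Cp(a_0,\dots,a_N;m_1,\dots,m_N)^*=\Cp(a_N^*,\dots,a_0^*;m_N^*,\dots,m_1^*).
\end{equation}

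\begin{lemma}\label{small}
Let $r,L$ be positive integers, $N=8r^2$ and $0<\delta\le1$. Let $Z$ be a contraction on a Hilbert space whose restriction to a closed subspace of codimension at most $r$ has norm at most $\delta$. Then
\[
\|\Cp(Z^{k_0},\dots,Z^{k_N};m_1,\dots,m_N)\|\le N!\,3^N\delta^{LN/4}
\]
for all contractions $m_i$ and all integers $k_i\ge2L$.
\end{lemma}

\begin{proof}
For an operator $Y$ let $v(Y)$ be the supremum of $\|Y\xi_1\wedge\dots\wedge Y\xi_{2r}\|$ over all orthonormal systems $\xi_1,\dots,\xi_{2r}$. The function $v$ is submultiplicative, and the norm under the supremum depends only on the span of the system. Every subspace of dimension $2r$ has an orthonormal basis with $r$ vectors in the given subspace of codimension at most $r$. Hence $v(Z)\le\delta^r$ by Hadamard's inequality, and $v(Z^L)\le\delta^{rL}$.

Let $p$ be the spectral projection of $|Z^L|$ for the interval $(\delta^{L/2},\infty)$. Its rank is less than $2r$, since otherwise $v(Z^L)>\delta^{rL}$. So $F=Z^Lp$ is a contraction of rank less than $2r$, and $\|Z^L-F\|\le\delta^{L/2}$.

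The operator to be estimated equals $\Cp(D_0,\dots,D_N;Y_1,\dots,Y_N)$, where $Y_i=Z^Lm_iZ^L$ and the $D_i$ are nonnegative powers of $Z$. Write
\[
Y_i=Fm_iF+Y_i',\qquad \|Y_i'\|\le2\delta^{L/2},
\]
and expand by linearity. A term with exactly $j$ arguments $Y_i'$ has norm at most $N!\,2^j\delta^{Lj/2}$. The operators $Fm_iF$ lie in a space of dimension less than $4r^2=N/2$, so the term vanishes unless $j>N/2$. Since $\sum_j\binom Nj2^j=3^N$, the estimate follows.
\end{proof}

In the opposite direction we use the standard staircase argument.

\begin{lemma}\label{nonzero}
Let $e\in\cB(H)$ have infinite rank, and let $\mathcal{M}$ be a unital self-adjoint irreducible subalgebra of $\cB(H)$. For each $N$ there are $m_1,\dots,m_N\in\mathcal{M}$ with $\Cp(e,\dots,e;m_1,\dots,m_N)\ne0$.
\end{lemma}

\begin{proof}
The algebra $\mathcal{M}$ is strongly dense in $\cB(H)$, and the expression is strongly continuous in each $m_i$ separately. So it suffices to find the $m_i$ in $\cB(H)$. Choose vectors $\xi_i,\zeta_i$, $0\le i\le N$, with $\langle e\xi_i,\zeta_j\rangle=\delta_{ij}$, and put $m_i\xi=\langle\xi,\zeta_i\rangle\xi_{i-1}$. Then $m_iem_j=0$ unless $j=i+1$. Only the identity permutation contributes, and its term sends $\xi_N$ to $e\xi_0\ne0$.
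\end{proof}

\subsection{Towers and their ideals}

Let $\cF$ be the free unital algebra on letters $x_1,x_2,\dots$, graded by $\deg x_j=j$. Its component $\cF_n$ of degree $n$ has dimension at most $2^n$. We give $\cF$ the inner product in which the words are orthonormal, and denote the norm by $|\cdot|$. A word has at most one initial segment of a given degree. Therefore $|fg|=|f||g|$ for homogeneous $f$ and $g$.

A \textit{tower} is a sequence of homogeneous polynomials $\psi_s$, of degrees $n_s$, obtained in the following way. We start with $\psi_0=x_1$. At step $s$ we put
\[
r=n_s2^{n_s},\qquad N=8r^2,
\]
and choose
\begin{itemize}
\item[(a)] distinct letters $y,y',u_1,\dots,u_N,v_1,\dots,v_N$ of degrees greater than $n_s$;
\item[(b)] an integer $L\ge N$ and integers $k_0,\dots,k_N\in[2L,4L]$.
\end{itemize}
Then we set
\begin{equation}\label{tower}
\psi_{s+1}=y\,\Cp(\psi_s^{k_N},\dots,\psi_s^{k_0};v_N,\dots,v_1)\,
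\Cp(\psi_s^{k_0},\dots,\psi_s^{k_N};u_1,\dots,u_N)\,y'.
\end{equation}
All these data depend on $s$, which we suppress in the notation. The number $K=2(k_0+\dots+k_N)$ of factors $\psi_s$ in each summand satisfies
\begin{equation}\label{K}
4L(N+1)\le K\le16LN,\qquad Kn_s\le n_{s+1}.
\end{equation}
In particular $n_s\ge2^s$. The letters chosen at step $s$ have degrees strictly between $n_s$ and $n_{s+1}$, so different steps use different letters.

Fix a tower, and let $W_s$ be the set of words occurring in $\psi_s$. By induction, all words of $W_s$ have the same number of letters, and the expansion of \eqref{tower} produces no word twice. So each $w\in W_s$ has a coefficient $\varepsilon(w)=\pm1$ in $\psi_s$, and
\begin{equation}\label{normpsi}
|\psi_s|^K\le|\psi_{s+1}|.
\end{equation}

An occurrence of a word from $W_s$ as a subword is called a \textit{block of level $s$}. Subwords always consist of consecutive letters.

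\begin{lemma}\label{blocks}
Let $w\in W_t$.
\begin{itemize}
\item[(i)] Any two blocks of $w$ are nested or disjoint. Their positions and levels are the same for all words of $W_t$.
\item[(ii)] For $s\le t$, the word $w$ is a concatenation of blocks of level $s$ and letters of degree greater than $n_s$.
\item[(iii)] If a block $v\in W_s$ of $w$ is replaced by $v'\in W_s$, the resulting word $w'$ lies in $W_t$, and $\varepsilon(w')\varepsilon(v')=\varepsilon(w)\varepsilon(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
Unwinding \eqref{tower} exhibits in $w$ certain blocks of levels $0,\dots,t$, which we call its constituents. All the assertions hold for constituents by construction. It remains to see that every block is a constituent. This is clear for level $0$. A block of level $s+1$ begins with the letter $y$ of step $s$. This letter occurs in $w$ only at the beginning of a constituent of level $s+1$. The block and the constituent have the same number of letters, so they coincide.
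\end{proof}

A word is \textit{allowed} if it is a subword of a word from some $W_t$. Here $t$ can be taken arbitrarily large. The \textit{ideal of the tower} is the homogeneous ideal $I$ of $\cF$ generated by the words which are not allowed and by the elements
\[
\varepsilon(v)v-\varepsilon(v')v',\qquad v,v'\in W_s,\quad s\ge0.
\]
For an allowed word $w$, let $P_w$ be the polynomial obtained by replacing each maximal block of $w$ with the polynomial $\psi_s$ of the same level. Thus $P_w$ is a product of polynomials $\psi_s$ and of the letters of $w$ lying outside its blocks. We call these the \textit{factors} of $P_w$. Let $\cP_n$ be the set of all $P_w$ of degree $n$.

\begin{lemma}\label{ideal}
\begin{itemize}
\item[(i)] Every $\psi_t$ is orthogonal to $I$.
\item[(ii)] For $f\in\cF_n$,
\[
\operatorname{dist}(f,I\cap\cF_n)^2\le\sum_{P\in\cP_n}\frac{|\langle f,P\rangle|^2}{|P|^2}.
\]
\item[(iii)] For every $s$ and every allowed $w$, the factors of $P_w$ of degree less than $n_s$ have total degree at most $2n_s$.
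\item[(iv)] The sequence $\operatorname{card}\cP_n$ is subexponential.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The ideal $I$ is spanned by words which are not allowed and by elements $\varepsilon(v)avb-\varepsilon(v')av'b$, where $a,b$ are words and $v,v'\in W_s$. The former do not occur in $\psi_t$. The latter are orthogonal to $\psi_t$ by Lemma \ref{blocks}(iii).

(ii) The polynomial $P_w$ is a sum, with signs, of the words $w'$ obtained from $w$ by replacing maximal blocks with blocks of the same levels. By Lemma \ref{blocks}, each $w'$ is allowed and has its blocks at the same positions as $w$. So $P_{w'}=P_w$. Consequently the supports of the polynomials in $\cP_n$ partition the set of allowed words of degree $n$, and these polynomials are pairwise orthogonal. The signed words of one $P_w$ are congruent to each other modulo $I$. Hence every element of $\cF_n$ orthogonal to $I$ is a linear combination of $\cP_n$. The inequality follows.

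(iii) Let $w$ be a subword of $\tilde w\in W_t$ with $t\ge s$. By Lemma \ref{blocks}(i) and (ii), the part of $w$ corresponding to a factor of degree less than $n_s$ lies in a block of $\tilde w$ of level $s$. This block meets $w$, but by the definition of the factors it is not contained in $w$. There are at most two such blocks.

(iv) By (iii), a polynomial from $\cP_n$ has at most $2n_s+n/n_s$ factors. There are at most two possible factors of each degree. So
\[
\operatorname{card}\cP_n\le\sum_{m\le2n_s+n/n_s}2^m\binom nm
\]
for every $s$. As $n_s\to\infty$, this proves (iv).
\end{proof}

\subsection{Rank one perturbations}

For a sequence $T=(T_j)$ in a unital algebra and $f\in\cF$, let $f(T)$ be the result of the substitution $x_j\mapsto T_j$.

\begin{proposition}\label{key}
Let $S=(S_j)$ and $T=(T_j)$ be bounded sequences of operators on a Hilbert space. Suppose that $\|f(S)\|\le|f|$ for all homogeneous $f\in\cF$, and that each $T_j-S_j$ has rank at most one. Then there is a subexponential sequence $c_n$ such that
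\[
\|P(T)\|\le c_n|P|\qquad\text{for all }P\in\cP_n.
\]
\end{proposition}

\begin{proof}
Take $M\ge1$ with $\|T_j\|\le M$ for all $j$, and put
\[
\mu_s=\max\{1,\|\psi_s(T)\|/|\psi_s|\},\qquad \gamma_s=n_s^{-1}\log\mu_s .
\]
We first show that $\gamma_s\to0$.

Fix $s$. For $w\in W_s$ the operator $w(T)-w(S)$ has rank at most $n_s$. Hence $\psi_s(T)-\psi_s(S)$ has rank at most $r=n_s2^{n_s}$. On its kernel the contraction $Z=\psi_s(T)/(\mu_s|\psi_s|)$ has norm at most $\mu_s^{-1}$. Applying Lemma \ref{small} to both Capelli polynomials in \eqref{tower}, we obtain
\[
\|\psi_{s+1}(T)\|\le M^{2N+2}\,(\mu_s|\psi_s|)^K\,(N!\,3^N)^2\,\mu_s^{-LN/2}.
\]
By \eqref{K} and the inequality $L\ge N$,
\[
2N+2\le K,\qquad (N!\,3^N)^2\le(3N)^{2N}\le2^{4N^2}\le2^K,\qquad LN/2\ge K/32.
\]
Together with \eqref{normpsi} this gives $\mu_{s+1}\le(2M)^K\mu_s^{31K/32}$. Since $Kn_s\le n_{s+1}$,
\[
\gamma_{s+1}\le\frac{31}{32}\,\gamma_s+\frac{\log(2M)}{n_s},
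\]
and therefore $\gamma_s\to0$.

It follows that there are numbers $\beta_1\ge\beta_2\ge\cdots$ tending to zero such that $\|f(T)\|\le e^{d\beta_d}|f|$ whenever $f$ is a letter or a polynomial $\psi_s$ and $d=\deg f$. The norm of $P\in\cP_n$ is the product of the norms of its factors. So Lemma \ref{ideal}(iii) yields
\[
\|P(T)\|\le\exp(2n_s\beta_1+n\beta_{n_s})\,|P|
\]
for every $s$. Take for $c_n$ the infimum of these constants over $s$.
\end{proof}

\section{Banach algebras associated with a tower}

\subsection{The radical algebra}

Fix a tower with ideal $I$. Let $E_n=\cF_n/(I\cap\cF_n)$, with the quotient norm, again denoted by $|\cdot|$. These are finite-dimensional Hilbert spaces, $E_0=\mathbb{C}$, and $|ab|\le|a||b|$ for $a\in E_m$, $b\in E_n$.

By a \textit{weight} we mean a nondecreasing sequence $\omega$ with $\omega(0)=1$ and $\omega(m+n)\le\omega(m)\omega(n)$. Let $R_\omega$ be the Banach algebra of all series $a=\sum_{n\ge1}a_n$, $a_n\in E_n$, such that
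\[
\|a\|_\omega=\sum_{n\ge1}\omega(n)|a_n|<\infty .
\]
For the weight $\omega(n)=t^n$, $t\ge1$, we write $R_t$ and $\|\cdot\|_t$.

The next proof uses the usual realization of an inverse series by a rank one perturbation of the backward shifts.

\begin{proposition}\label{analytic}
If $a\in R_t$ for some $t>1$, then $1-a$ is invertible in $(R_1)^1$.
\end{proposition}

\begin{proof}
We regard formal series in the letters $x_j$ as functions on words, and denote the empty word by $\varnothing$. Let $\mathcal{H}$ be the Hilbert space of square summable series. Lift each $a_n$ to an element $\tilde a_n\in\cF_n$ of the same norm. Then $f=\sum_nt^n\tilde a_n$ belongs to $\mathcal{H}$. Let $g=\sum_{n\ge0}g_n$, $g_n\in\cF_n$, be the formal inverse of $1-f$.

For any series $\xi$ put $(S_j\xi)(w)=\xi(wx_j)$. Then $(v(S)\xi)(w)=\xi(wv)$ for every word $v$. When $v$ runs over the words of a fixed degree, the map $(w,v)\mapsto wv$ is injective. So the Cauchy--Schwarz inequality gives $\|h(S)\|\le|h|$ on $\mathcal{H}$ for each homogeneous $h\in\cF$. Define operators on $\mathcal{H}$ by
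\[
T_j\xi=S_j\xi+\xi(\varnothing)S_jf .
\]
The sequences $S$ and $T$ satisfy the assumptions of Proposition \ref{key}.

For any two series one has $S_j(\zeta\xi)=\zeta\,S_j\xi+\xi(\varnothing)S_j\zeta$. From $g=1+gf$ we get $S_jg=g\,S_jf$, and hence $S_j(g\xi)=g\,T_j\xi$ for $\xi\in\mathcal{H}$. By iteration, $v(S)g=g\cdot(v(T)1)$. Evaluation at $\varnothing$ gives
\[
g(v)=(v(T)1)(\varnothing)
\]
for every word $v$. The polynomials $P\in\cP_n$ have real coefficients, so $|\langle g_n,P\rangle|\le\|P(T)\|$. By Proposition \ref{key} and Lemma \ref{ideal}(ii) and (iv), the norms of the images $\bar g_n\in E_n$ of the $g_n$ form a subexponential sequence. Thus $\sum_nt^{-n}\bar g_n$ converges in $(R_1)^1$. Its sum is the inverse of $1-a$.
\end{proof}

\begin{theorem}\label{radical}
For every tower there is a weight $\omega$ with $\omega(n)\le e^n$ such that the Banach algebra $R_\omega$ is radical.
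\end{theorem}

\begin{proof}
Put $t_k=e^{1/k}$ for $k\ge1$. The set $\Omega_k=\{a:\|a\|_{t_k}\le k\}$ is compact in $R_1$, because the spaces $E_n$ are finite-dimensional. By Proposition \ref{analytic} and the continuity of inversion,
\[
M_k=\sup\{\|(1-a)^{-1}\|_1:a\in\Omega_k\}<\infty .
\]
Choose integers $0=d_0<d_1<\cdots$ with $e^{d_k/k}>kM_k$. Define $\omega$ by $\omega(0)=1$ and
\[
\omega(n)=e^{1/k}\omega(n-1)\qquad\text{for }d_{k-1}<n\le d_k .
\]
Since $\log\omega$ is concave and increasing, $\omega$ is a weight. Moreover $\omega(n)\le e^n$, $\omega(n)^{1/n}\to1$, and $\omega(n)\ge t_k^n$ for $n\le d_k$.

Let $a\in R_\omega$, and write $a_{\le d}$ for the sum of its components of degree at most $d$. Take $k\ge\|a\|_\omega$. Then $a_{\le d_k}\in\Omega_k$ and
\[
\|a-a_{\le d_k}\|_1\le k/\omega(d_k)<M_k^{-1}.
\]
So $1-a$ is invertible in $(R_1)^1$. The same holds for all scalar multiples of $a$. Hence $a$ is quasinilpotent in $R_1$.

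It remains to compare the spectral radii. Expanding $a^m$ and using the properties of a weight, we obtain
\[
\|a^m\|_\omega\le\omega(md)\,\bigl(\|a_{\le d}\|_1+\|a-a_{\le d}\|_\omega\bigr)^m .
\]
Take $m$-th roots, let $m\to\infty$, and then let $d\to\infty$. This shows that the spectral radius of $a$ in $R_\omega$ is at most $\|a\|_1$. Applied to the powers of $a$, this inequality bounds the spectral radius by $\inf_j\|a^j\|_1^{1/j}=0$.
\end{proof}

\subsection{The symmetric algebra}

We now place $R_\omega$ inside a symmetric algebra of operators in such a way that $(R_\omega)^1$ is also a quotient.

\begin{theorem}\label{model}
Let $R=R_\omega$ be as in Theorem \ref{radical}. There are a separable infinite-dimensional Hilbert space $H$, a unital Banach $*$-algebra $\cA$ continuously embedded in $\cK(H)^1=\cK(H)+\mathbb{C}1$ as a dense $*$-subalgebra, and continuous homomorphisms $\lambda:R\to\cA$ and $\kappa:\cA\to R^1$ with the following properties.
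\begin{itemize}
\item[(i)] $\kappa(1)=1$, $\kappa(\lambda(a))=a$ and $\kappa(\lambda(a)^*)=0$ for $a\in R$.
\item[(ii)] If $a\in R$ has no components of degree less than $m$, then the operator norm of $\lambda(a)$ is at most $e^{-m^3}\|a\|_\omega$.
\item[(iii)] $\cA$ is inverse-closed in $\cB(H)$. In particular, $\cA$ is symmetric.
\end{itemize}
\end{theorem}

\begin{proof}
Put $H_n=E_0\oplus\dots\oplus E_n$ and $H=\bigoplus_{n\ge0}H_n$. We describe operators on $H$ by block matrices $(X_{nm})$, where $X_{nm}:H_m\to H_n$. Left multiplication by $a\in E_i$ maps $H_m$ into $H_{m+i}$ and has norm exactly $|a|$. For $a\in R$ let $\lambda(a)$ have the entries
\[
\lambda(a)_{nm}\xi=e^{m^3-n^3}a_{n-m}\xi\quad(n>m),\qquad \lambda(a)_{nm}=0\quad(n\le m).
\]
For $a\in E_i$ this is a compact operator of norm at most $e^{-i^3}|a|$. So $\lambda$ is a continuous homomorphism into $\cK(H)$, and (ii) holds.

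Let $\cJ$ be the space of block matrices with
\[
\|X\|_\cJ=\sum_{n,m}\nu(n,m)\|X_{nm}\|<\infty,\qquad
\nu(n,m)=e^{|n^3-m^3|}\omega(n)\omega(m).
\]
It is a Banach $*$-algebra of compact operators in which the finite block matrices are dense. The inequality $\nu(n,m)\le e^{|n^3-l^3|}\omega(|n-l|)\nu(l,m)$ shows that multiplication by $\lambda(a)$ or $\lambda(a)^*$, on either side, maps $\cJ$ into itself with norm at most $\|a\|_\omega$.

Next we estimate the mixed products. The $(n,m)$ entry of $\lambda(a)\lambda(b)^*$ is a sum over $l<\min(n,m)$. Since $\min(n,m)^3-l^3\ge l^2$, the norm of the $l$-th term, multiplied by $\nu(n,m)$, is at most
\[
e^{2l-2l^2}\,\omega(n-l)|a_{n-l}|\,\omega(m-l)|b_{m-l}|.
\]
The $(n,m)$ entry of $\lambda(a)^*\lambda(b)$ is a sum over $l>\max(n,m)$. Since $l^3-\max(n,m)^3\ge l^2$, the corresponding bound is $e^{2l-2l^2}|a_{l-n}||b_{l-m}|$. Hence both products belong to $\cJ$ and have norm at most $C\|a\|_\omega\|b\|_\omega$, where $C=\sum_{l\ge0}e^{2l-2l^2}$.

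Thus the operators
\[
Y=\alpha1+\lambda(a)+\lambda(b)^*+X,\qquad \alpha\in\mathbb{C},\quad a,b\in R,\quad X\in\cJ,
\]
form a dense $*$-subalgebra $\cA$ of $\cK(H)^1$. The decomposition is unique. Indeed, along the diagonal $n-m=i$ the numbers $e^{|n^3-m^3|}\|Y_{nm}\|$ tend to $|a_i|$, $|\alpha|$ or $|b_{-i}|$ according as $i>0$, $i=0$ or $i<0$. With the norm
\[
|\alpha|+C(\|a\|_\omega+\|b\|_\omega+\|X\|_\cJ)
\]
the algebra $\cA$ is a Banach $*$-algebra. The subspace $\lambda(R)^*+\cJ$ is an ideal, so $\kappa(Y)=\alpha+a$ is a homomorphism satisfying (i).

To prove (iii), let $Y$ be invertible in $\cB(H)$. Then $\alpha\ne0$, and we may take $\alpha=1$. Since $R$ is radical, $U=(1+\lambda(a))(1+\lambda(b))^*$ is invertible in $\cA$. As $Y-U\in\cJ$, we can write $U^{-1}Y=1+X_1+X_2$, where $\|X_1\|_\cJ<1$ and $X_2$ is a finite block matrix. Then $1+X_1$ is invertible in $\cA$, and
\[
(1+X_1)^{-1}U^{-1}Y=1+F
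\]
with $F\in\cA$ of finite rank. The operator $1+F$ is invertible and algebraic, so its inverse is a polynomial in $F$. Hence $Y^{-1}\in\cA$.
\end{proof}

\section{Tensor products and group algebras}

\subsection{Towers adapted to a representation}

So far the tower was arbitrary. We now choose it to suit the second factor.

\begin{proposition}\label{adapted}
Let $B$ be a unital Fr\'echet algebra with an antiliminal representation $\pi$. There are a tower $(\psi_s)$ and a sequence $b=(b_j)$ in $B$ such that $q_j(b_j)\le j^{-j}$ for $j\ge2$ and
\[
\|\pi(\psi_s(b))\|\ge100^{-n_s}\qquad\text{for all }s.
\]
\end{proposition}

\begin{proof}
We construct the tower and assign elements of $B$ to its letters by induction, keeping each $\pi(\psi_s(b))$ positive and nonzero. Let $\alpha_s$ denote the norm of this operator. Put $b_1=1$, so that $\alpha_0=1$. Letters which are never used receive the value $0$.

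Suppose that $\psi_s$ has been constructed. Put $h=\alpha_s^{-1}\pi(\psi_s(b))$ and $e=\varphi(h)$, where $\varphi(t)=\max\{0,2t-1\}$. The operator $e$ is nonzero and belongs to the norm closure of $\pi(B)$, so it has infinite rank. Let $N$ be the number prescribed for step $s$. By Lemma \ref{nonzero} there are $m_1,\dots,m_N\in B$ with
\[
2c:=\|\Cp(e,\dots,e;\pi(m_1),\dots,\pi(m_N))\|>0 .
\]
Take $m_i'\in B$ with $\pi(m_i')=\pi(m_i)^*$. Choose letters as in (a), and assign the values
\[
u_i\mapsto\tau m_i,\qquad v_i\mapsto\tau m_i',\qquad y\mapsto\tau1,\qquad y'\mapsto\tau1 .
\]
Here $\tau>0$ is so small that $q_j(b_j)\le j^{-j}$ for these letters.

It remains to choose $L$ and the $k_i$. The Bernstein polynomials
\[
Q_L(t)=\sum_{k=0}^{4L}\varphi\Bigl(\frac k{4L}\Bigr)\binom{4L}kt^k(1-t)^{4L-k}
\]
converge to $\varphi$ uniformly on $[0,1]$. So for all large $L$,
\[
\|\Cp(Q_L(h),\dots,Q_L(h);\pi(m_1),\dots,\pi(m_N))\|\ge c .
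\]
The polynomial $Q_L$ involves only the powers $t^k$ with $2L\le k\le4L$, and the sum of the moduli of its coefficients is at most $3^{4L}$. Expanding by linearity, we find $k_0,\dots,k_N\in[2L,4L]$ such that the operator
\[
V=\Cp(h^{k_0},\dots,h^{k_N};\pi(m_1),\dots,\pi(m_N))
\]
satisfies $\|V\|\ge c\,3^{-4L(N+1)}\ge c\,3^{-K}$. With these data, \eqref{adj} and \eqref{tower} give
\[
\pi(\psi_{s+1}(b))=\tau^{2N+2}\alpha_s^K\,V^*V .
\]
This operator is positive, and $\alpha_{s+1}\ge\tau^{2N+2}c^2(\alpha_s/9)^K$. The numbers $\tau$, $c$ and $N$ do not depend on $L$, while $K\ge L$. So we can fix $L\ge N$ for which
\[
\alpha_{s+1}\ge(\alpha_s/10)^K .
\]

Finally put $\eta_s=\min\{1,\alpha_s\}^{1/n_s}$. Since $K\le n_{s+1}/n_s$, we have $\eta_{s+1}\ge10^{-1/n_s}\eta_s$. As $\eta_0=1$ and $\sum_s1/n_s\le2$, it follows that $\eta_s\ge1/100$.
\end{proof}

\begin{theorem}\label{main}
Let $B$ be a unital Fr\'echet algebra with an antiliminal representation. Then there is a tower whose radical Banach algebra $R=R_\omega$ has the following property: for some $z\in R\pt B$ the element $1-z$ is not invertible in $R^1\pt B$.
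\end{theorem}

\begin{proof}
Take the tower and the sequence $b$ from Proposition \ref{adapted}, and $\omega$ from Theorem \ref{radical}. Let $\bar w$ denote the image of a word $w$ in $R^1$. Since $\|\bar x_j\|_\omega\le e^j$, the series
\[
z=\sum_{j\ge1}300^j\,\bar x_j\otimes b_j
\]
converges absolutely in $R\pt B$.

Suppose that $1-z$ has an inverse $u$. The projections of $R^1$ onto the spaces $E_n$ are continuous, so $u$ has homogeneous components $u_n\in E_n\otimes B$. The equation $u=1+zu$ determines them recursively:
\[
u_n=300^n\sum_{\deg w=n}\bar w\otimes w(b).
\]
By Lemma \ref{ideal}(i), the formula $\phi_s(a)=\langle a_{n_s},\psi_s\rangle/|\psi_s|$ defines a functional of norm at most one on $R^1$. Hence the operators $(\phi_s\otimes\pi)(u)$ form a bounded sequence. But $|\psi_s|\le2^{n_s}$, and therefore
\[
\|(\phi_s\otimes\pi)(u)\|=300^{n_s}\,\frac{\|\pi(\psi_s(b))\|}{|\psi_s|}\ge\Bigl(\frac32\Bigr)^{n_s},
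\]
a contradiction.
\end{proof}

\subsection{Banach $*$-algebras and $C^*$-algebras}

\begin{corollary}\label{star}
Let $B$ be a Banach $*$-algebra whose enveloping $C^*$-algebra is not of type I.
\begin{itemize}
\item[(i)] There is a radical Banach algebra $R$ such that $R\pt B$ is not radical.
\item[(ii)] There is a symmetric Banach $*$-algebra $\cA$, dense and inverse-closed in $\cK(H)^1$, such that $\cA\pt B$ is not symmetric. Moreover, some element of $\cA\pt B$ has $1$ in its spectrum and becomes quasinilpotent in $\cK(H)^1\pt B$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Theorem \ref{main} gives a radical algebra $R=R_\omega$ for which $R\pt B^1$ is not radical. The closed ideal $R\pt B$ has the radical quotient $R$, so this ideal is not radical.

(ii) By (i), there is $z\in R\pt B$ with $1$ in its spectrum. Take $\cA$, $\lambda$ and $\kappa$ from Theorem \ref{model}, and put $u=(\lambda\otimes\id)(z)\in\cA\pt B$. The homomorphism $\kappa\otimes\id$ sends $u$ to $z$ and $u^*$ to $0$. So the spectrum of $u$ contains $1$, and the spectrum of the self-adjoint element $iu-iu^*$ contains $i$. Finally, $z^m$ has no components of degree less than $m$. By Theorem \ref{model}(ii), the norm of $u^m$ in $\cK(H)^1\pt B$ is at most $e^{-m^3}\|z\|^m$.
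\end{proof}

Combining (i) with Proposition \ref{typeI}, we obtain the following characterization.

\begin{theorem}\label{cstar}
A $C^*$-algebra $B$ is of type I if and only if $R\pt B$ is radical for every radical Banach algebra $R$.
\end{theorem}

\subsection{Group algebras}

\begin{theorem}\label{groups}
For a countable group $G$ the following conditions are equivalent.
\begin{itemize}
\item[(i)] $G$ is virtually abelian.
\item[(ii)] $\ell^1(G,A)$ is symmetric for every symmetric Banach $*$-algebra $A$.
\item[(iii)] $\ell^1(G,R)$ is radical for every radical Banach algebra $R$.
\item[(iv)] $\ell^1(G,A)$ is inverse-closed in $\ell^1(G,D)$ for every continuous, dense and inverse-closed inclusion $A\subset D$ of unital Banach algebras.
\end{itemize}
In \emph{(ii)} and \emph{(iv)} it suffices to consider the dense inverse-closed Banach $*$-subalgebras $A$ of $D=\cK(H)^1$, with $H$ separable.
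\end{theorem}

\begin{proof}
Condition (i) implies the others by Proposition \ref{va}. By Thoma's theorem \cite{Thoma}, $C^*(G)$ is of type I only if $G$ is virtually abelian. So if (i) fails, Corollary \ref{star} applies to $B=\ell^1(G)$ and shows that (ii), (iii) and (iv) all fail.
\end{proof}

In particular, for the discrete Heisenberg group one cannot replace $C^*$-algebras by symmetric algebras in the theorem of Leptin and Poguntke.

For locally compact groups, Corollary \ref{star} with $B=L^1(G)$ gives a necessary condition.

\begin{corollary}
Let $G$ be a locally compact group. Suppose that $L^1(G,A)$ is symmetric for all symmetric Banach $*$-algebras $A$, or that $L^1(G,R)$ is radical for all radical Banach algebras $R$. Then $G$ is of type I.
\end{corollary}

\subsection{Smooth crossed products}

Let $\theta$ be irrational, and let $A_\theta$ be the $C^*$-algebra generated by unitaries $U,V$ with $VU=e^{2\pi i\theta}UV$. The series $\sum a_{mn}U^mV^n$ with rapidly decreasing scalar coefficients form a Fr\'echet algebra $A_\theta^\infty$. For a Banach algebra $A$, the algebra $A\pt A_\theta^\infty$ consists of such series with coefficients in $A$. It is the smooth crossed product of $C^\infty(\mathbb{T},A)$ by the action of $\mathbb{Z}$ generated by the rotation through $2\pi\theta$.

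\begin{corollary}
For every irrational $\theta$ there is a dense inverse-closed Banach $*$-subalgebra $\cA$ of $\cK(H)^1$ such that $\cA\pt A_\theta^\infty$ is not inverse-closed in the $C^*$-tensor product $\cK(H)^1\otimes A_\theta$. Thus $C^\infty(\mathbb{T},\cA)$ is inverse-closed in $C(\mathbb{T},\cK(H)^1)$, but its smooth crossed product by the rotation is not inverse-closed in the $C^*$-crossed product.
\end{corollary}

\begin{proof}
The algebra $A_\theta$ is simple, unital and infinite-dimensional. So each of its irreducible representations restricts to an antiliminal representation of $A_\theta^\infty$. Take $R$ and $z$ from Theorem \ref{main}, and $\cA$ from Theorem \ref{model}. Put $u=(\lambda\otimes\id)(z)$. The element $1-u$ is not invertible in $\cA\pt A_\theta^\infty$, because $\kappa\otimes\id$ sends it to $1-z$. By Theorem \ref{model}(ii), the $C^*$-norm of $u^m$ is at most $e^{-m^3}M^m$ for some constant $M$. So $1-u$ is invertible in $\cK(H)^1\otimes A_\theta$. The assertion on $C^\infty(\mathbb{T},\cA)$ holds because inversion in the Banach algebra $\cA$ is a smooth map.
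\end{proof}

\end{document}
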